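\documentclass[a4paper,USenglish,cleveref]{lipics-v2021}

\hideLIPIcs
\nolinenumbers

\theoremstyle{plain}
\newtheorem{fact}[theorem]{Fact}

\newcommand\card[1]{\left|#1\right|}
\newcommand{\Q}{{\left\{0,1\right\}}}
\DeclareMathOperator{\un}{\mathbb{U}}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\gap}{gap}
\newcommand{\Ptime}{\mathsf{P}}
\newcommand{\PP}{\mathsf{PP}}

\title{Universal Sets and Spectral Gaps with Applications to Threshold \texorpdfstring{$k$}{k}-SAT}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}

\authorrunning{Claude}
\Copyright{Claude}

\begin{document}

\maketitle

\begin{abstract}
Let $\sigma(\phi)$ be the fraction of assignments that satisfy a $k$-CNF $\phi$. Akmal and Williams (FOCS'21) proved that for fixed $k$ and $\delta$ one can decide in linear time whether $\sigma(\phi) \ge \delta$. They asked whether the enormous dependence on $\delta$ for $k \ge 3$ can be reduced, perhaps to a polynomial in $1/\delta$. We determine this dependence. Our upper bounds start from the $\un_d$ dimension of Frankl, Gryaznov, and Talebanfard (ITCS'22), and our lower bounds come from formulas that miss the threshold by a single assignment. Let $A_k$ be the $k$th level of the Ackermann hierarchy, so that $A_3$ is the tower function. For every $k \ge 3$ we prove the following.

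\begin{itemize}
\item If $\delta$ has $b$ binary digits and $\sigma(\phi) < \delta$, then $\delta - \sigma(\phi) \ge 2^{-A_k(b+6)}$. For $\delta = 2^{-b}$ the difference can be at most $2^{-A_k(b+1)}$.

\item Whether $\sigma(\phi) \ge \delta$ can be decided in time $O(A_k(b+8)\card{\phi})$. It cannot be decided in time $A_k(b-1)\card{\phi}^{O(1)}$ unless $\Ptime = \PP$.

\item For $\delta = 1/2$ and growing width, the problem is solvable in nearly linear time for width $\alpha(n) - 1$ and is $\PP$-complete for width $\alpha(n) + 1$. Here $n$ is the number of variables and $\alpha$ is the inverse Ackermann function.
\end{itemize}
\end{abstract}

\section{Introduction}

The \emph{satisfaction probability} $\sigma(f)$ of a Boolean function $f$ is the probability that a uniformly random assignment satisfies it. Computing this number is $\#\Ptime$-hard already for $2$-CNF formulas~\cite{Val79}. Deciding whether a circuit has $\sigma \ge 1/2$, the problem Majority-SAT, is complete for the class $\PP$~\cite{Sim75,Gil77}. The usual translation of circuits into $3$-CNFs preserves the number of satisfying assignments. However, it adds variables and so moves the threshold to an exponentially small value. For such thresholds the problem on $3$-CNFs is indeed $\PP$-complete~\cite{BDK07}. The complexity for constant thresholds was understood only much later.

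\subsection{Threshold \texorpdfstring{$k$}{k}-SAT and spectral gaps}

In \emph{Threshold $k$-SAT} we are given a $k$-CNF $\phi$ and a rational $\delta \in (0,1]$, and we must decide whether $\sigma(\phi) \ge \delta$. Akmal and Williams~\cite{AW21} showed that for fixed $k$ and $\delta$ this takes linear time. For $k = 2$ the factor in front of $\card{\phi}$ is polynomial in $1/\delta$. For $k \ge 3$ their analysis gives a non-elementary factor, and they asked the following.

\begin{quote}
Can the dependence on $\delta$ be substantially improved for $k \ge 3$, possibly to a polynomial in $1/\delta$, or is there evidence that it cannot?
\end{quote}

The only lower bound that we know of comes from the threshold $2^{-n}$, where the problem is $k$-SAT. Under the Exponential Time Hypothesis~\cite{IPZ01} it rules out the factor $(1/\delta)^{o(1)}$, which leaves a polynomial dependence entirely possible.

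\subparagraph*{Spectral gaps.} Tantau~\cite{Tan22} found a structural reason for the tractability. He proved that the satisfaction probabilities of $k$-CNFs contain no infinite increasing sequence. Equivalently, for every $\delta > 0$ the \emph{spectral gap}
\[
  \gap_k(\delta) = \inf\{\delta - \sigma(\phi) : \text{$\phi$ is a $k$-CNF and } \sigma(\phi) < \delta\}
\]
is positive. To decide the threshold problem it is then enough to approximate $\sigma(\phi)$ with additive error below the gap, which an algorithm of Trevisan~\cite{Tre04} does. This turns the question of running time into an extremal question: how close to $\delta$ can a $k$-CNF come from below? We measure this by
\[
  G_k(b) = \max\left\{ \log \frac{1}{\gap_k(a/2^b)} : a = 1, \ldots, 2^b \right\}.
\]
All logarithms are to base $2$. The known upper bounds on $G_k$ are again non-elementary, and we are not aware of earlier examples showing that this is necessary.

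\subsection{Our contributions}

We answer the question of Akmal and Williams by determining $G_k$, and the best running time, up to an additive constant in the argument. Define
\[
  A_2(x) = 2^x, \qquad A_k(0) = 1, \qquad A_k(x+1) = A_{k-1}(A_k(x)) \quad \text{for } k \ge 3.
\]
Thus $A_3(x)$ is a tower of $x$ twos. The inverse functions are $\alpha_k(n) = \min\{x : A_k(x) \ge n\}$ and $\alpha(n) = \min\{k \ge 2 : A_k(k) \ge n\}$. In particular $\alpha_3 = \log^*$.

\subparagraph*{Universal sets.} Frankl, Gryaznov, and Talebanfard~\cite{FGT22} studied sets of coordinates in which every $d$ coordinates are shattered. A dense subset of $\Q^n$ may have VC-dimension only about $n/2$, but they showed that it has such a set omitting only boundedly many coordinates. For the solutions of a $d$-CNF the omitted variables meet every clause, so fixing them lowers the width by one. They used this to prove lower bounds for depth-$3$ circuits.

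We apply their bound not only to a formula but also to its restrictions by single literals. This gives a dichotomy: either some literal is almost forced, or fixing boundedly many variables lowers the width by \emph{two}. In the first case we can double the threshold, which removes one of its digits. In the second case we are one level lower in the Ackermann hierarchy. So each digit of the threshold costs one application of $A_{k-1}$. Our constructions reverse this argument, spending one almost forced literal on each application.

\subparagraph*{Applications.} The following results hold for all $k \ge 3$.

\begin{itemize}
\item \textit{Spectral gaps:} We show unconditionally that $A_k(b+1) \le G_k(b) \le A_k(b+6)$ (\cref{thm:gap}). The effect is visible for small parameters. There is a $3$-CNF with satisfaction probability $\frac14 - 2^{-2061}$, and a $4$-CNF whose satisfaction probability is below $\frac12$ by less than $2^{-2^{2059}}$.

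\item \textit{Running time:} Threshold $k$-SAT with a $b$-digit threshold is solvable in time $O(A_k(b+8)\card{\phi})$ (\cref{thm:algorithm}). Time $A_k(b-1)\card{\phi}^{O(1)}$ would imply $\Ptime = \PP$ (\cref{thm:hardness}). For $3$-CNFs the right factor is therefore a tower of height $\log(1/\delta) \pm O(1)$ when $\delta$ is a power of two, and the problem is $\PP$-complete for thresholds $\delta \ge 2^{-\log^* n}$. The upper bounds extend to all rational thresholds.

\item \textit{Majority-SAT:} We locate the width at which the threshold $1/2$ becomes hard. Width $\alpha(n) - 1$ is solvable in time $O(\card{\phi}\log n)$, and width $\alpha(n) + 1$ is $\PP$-complete (\cref{thm:majority}).
\end{itemize}

\section{The \texorpdfstring{$\un_d$}{U\_d} dimension and spectral gaps}

A clause is a disjunction of literals on distinct variables, and a $k$-CNF has clauses with at most $k$ literals. We write $\sat(\phi)$ for the set of satisfying assignments. Adding unused variables does not change $\sigma(\phi)$. A \emph{hitting set} of $\phi$ is a set of variables that meets every clause.

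\begin{definition}[\cite{FGT22}]
Let $S \subseteq \Q^n$. A set $I \subseteq [n]$ with $\card{I} \ge d$ is \emph{$d$-universal} for $S$ if the projection of $S$ to any $d$ coordinates of $I$ is all of $\Q^d$. The largest size of such a set is denoted by $\un_d(S)$.
\end{definition}

\begin{theorem}[Frankl, Gryaznov, and Talebanfard~\cite{FGT22}]\label{thm:fgt}
Let $n \ge r \ge d \ge 1$ and $r \ge (1 - 1/d)n$. If $S \subseteq \Q^n$ has no $d$-universal set of size $r+1$, then $\card{S} \le 2^n (1 - 2^{-d})^{n-r}$.
\end{theorem}

The next lemma is their hitting set argument, in the range of parameters that we need. A bound weaker by a factor of $k$ also follows from a maximal family of disjoint clauses, as in~\cite{Tre04,AW21}. We will use that greedy version in the algorithm.

\begin{lemma}\label{lm:hitting}
Let $k \ge 1$ and $x \ge 0$. A $k$-CNF $\phi$ with $\sigma(\phi) \ge 2^{-x}$ has a hitting set of size at most $2^k x$.
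\end{lemma}

\begin{proof}
Put $h = \lfloor 2^k x \rfloor$, and add unused variables until there are $n \ge k(h+2)$ of them. Then $r = n - h - 1$ satisfies the assumptions of \cref{thm:fgt} with $d = k$. Since $(1 - 2^{-k})^{h+1} < e^{-x} \le \sigma(\phi)$, the set $\sat(\phi)$ has a $k$-universal set $I$ of size $n - h$. If all variables of some clause were in $I$, universality would give a satisfying assignment of $\phi$ that falsifies this clause. So the $h$ variables outside $I$ meet every clause.
\end{proof}

\begin{definition}
A Boolean function $f$ is a \emph{$(k,h)$-function} if there is a set $X$ of at most $h$ variables such that, for every assignment $\rho$ to $X$, the restriction $f|_\rho$ is expressible as a $k$-CNF. Following~\cite{WGS03}, we call $X$ a \emph{backdoor}.
\end{definition}

A hitting set of a $k$-CNF is a backdoor to $(k-1)$-CNFs. The following dichotomy gains a second unit of width.

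\begin{lemma}\label{lm:dichotomy}
Let $k \ge 3$, let $x \ge 4^{k+2}$ be an integer, and let $\phi$ be a $k$-CNF. Then at least one of the following holds.
\begin{enumerate}
\item There is a literal $\ell$ with $\sigma(\phi|_{\ell = 0}) \le 2^{-x-1}$.
\item $\phi$ is a $(k-2, x^3)$-function.
\end{enumerate}
\end{lemma}

\begin{proof}
A formula without variables satisfies the second statement. Suppose that $\phi$ has a variable and that the first statement fails. Averaging over the two values of that variable gives $\sigma(\phi) > 2^{-x-1}$. Put $w = 2^k(x+1)$. By \cref{lm:hitting}, $\phi$ has a hitting set $X$ of size at most $w$. By the same lemma, for every literal $\ell$ on a variable of $X$, the formula $\phi|_{\ell = 0}$ has a hitting set $X_\ell$ of size at most $w$. Let $Y$ be the union of $X$ and all the sets $X_\ell$. Then
\[
  \card{Y} \le w + 2w^2 \le 12 \cdot 4^k x^2 \le x^3.
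\]
Every clause $C$ of $\phi$ contains a literal $\ell$ on a variable of $X$. Deleting $\ell$ from $C$ leaves a clause of $\phi|_{\ell=0}$, which contains a variable of $X_\ell$. So $C$ has two distinct variables in $Y$, and every assignment to $Y$ leaves a $(k-2)$-CNF.
\end{proof}

We collect the properties of the Ackermann hierarchy that we use. We write $A^{(j)}$ for the $j$-fold iterate of $A$.

\begin{fact}\label{fact:ackermann}
For $k \ge 2$ the function $A_k$ is increasing and $A_k(x) \ge 2^x$. For $k \ge 3$,
\[
  A_k(x+j) = A_{k-1}^{(j)}(A_k(x)), \qquad A_k(x+1) \ge 2^{A_k(x)}, \qquad A_k(4) \ge 8k + 16.
\]
\end{fact}

\begin{proof}
The identity is the definition. By induction on $k$ we have $A_k(x+1) \ge 2^{A_k(x)} \ge 2A_k(x)$ for $k \ge 3$, which also gives the first sentence. Finally, $A_3(4) = 65536$ and $A_{k+1}(4) = A_k(A_{k+1}(3)) \ge A_k(8) \ge 2^{A_k(4)}$.
\end{proof}

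We can now state the lower bound on the gap. For a threshold with $b$ binary digits take $q = 1$ and $j = 0$. For an arbitrary rational threshold $\delta = a/q$ take $b = \lceil \log(1/\delta) \rceil$ and $j = \alpha_k(q)$.

\begin{theorem}\label{thm:upper}
Let $k \ge 3$, $b, j \ge 0$ and $1 \le q \le A_k(j)$ be integers. Suppose that $\delta \ge 2^{-b}$ and that $q2^b\delta$ is an integer. Then every $k$-CNF $\phi$ with $\sigma(\phi) < \delta$ satisfies
\[
  \sigma(\phi) \le \delta - 2^{-A_k(b+j+6)}.
\]
\end{theorem}

To handle the second case of the dichotomy we need a cruder bound for functions with a small backdoor. Its proof follows the pattern of~\cite{AW21,Tan22}: the next piece of the function is either simple or negligible. Define
\[
  p_1(h) = 4^h, \qquad p_k(h) = A_{k+1}(4^h) \quad \text{for } k \ge 2.
\]

\begin{lemma}\label{lm:backdoor}
Let $k \ge 1$ and $h \ge k+3$ be integers, let $f$ be a $(k,h)$-function, and let $\delta$ be a rational number with denominator at most $2^h$. If $\sigma(f) < \delta$, then $\sigma(f) \le \delta - 2^{-p_k(h)}$.
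\end{lemma}

\begin{proof}
We use induction on $k$. Let $k = 1$ and let $q \le 2^h$ be the denominator of $\delta$. The satisfaction probability of a $1$-CNF is zero or a power of two. Hence $\sigma(f) = 2^{-e_1} + \cdots + 2^{-e_t}$ with integers $0 \le e_1 \le \cdots \le e_t$ and $t \le 2^h$. Put $d_i = \delta - 2^{-e_1} - \cdots - 2^{-e_i}$, so that $d_0 = \delta \ge 1/q$. For $i \ge 1$, $d_i$ is a positive multiple of $2^{-e_i}/q$. If $2^{-e_i} \le d_{i-1}/2$, then $d_i \ge d_{i-1}/2$. Otherwise $d_i \ge 2^{-e_i}/q > d_{i-1}/(2q)$. It follows that
\[
  \delta - \sigma(f) = d_t \ge q^{-1}(2q)^{-t} \ge 2^{-h - (h+1)2^h} \ge 2^{-4^h}.
\]

Now let $k \ge 2$ and write $A = A_k$.

\begin{claim}\label{clm:step}
For every integer $x \ge k+3$ we have $x + 2^k(p_{k-1}(x) + 1) \le A^{(4)}(x)$.
\end{claim}

\begin{claimproof}
Put $z = A^{(3)}(x)$. Since $4^x \le 2^{2^x} \le A^{(2)}(x)$, we have $p_{k-1}(x) \le A(4^x) \le z$. Also $z \ge x$ and $z \ge 2^x \ge 2^{k+3}$. So the left-hand side is at most $2^{k+2}z \le z^2 \le 2^z \le A(z)$.
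\end{claimproof}

Let $X$ be a backdoor for $f$. List the assignments to $X$ as $\rho_1, \ldots, \rho_L$, where $L \le 2^h$, in non-increasing order of $\sigma(f|_{\rho_i})$. Let $f_i$ be the function that agrees with $f$ on the extensions of $\rho_1, \ldots, \rho_i$ and is zero elsewhere. Put $h_0 = h$ and $h_{i+1} = A^{(4)}(h_i)$. The function $f_0$ is zero, so it is a $(k-1, h_0)$-function with backdoor $X$.

Suppose that $f_i$ is a $(k-1, h_i)$-function with a backdoor containing $X$, and put $p = p_{k-1}(h_i)$. As $\sigma(f_i) \le \sigma(f) < \delta$, the induction hypothesis gives $\sigma(f_i) \le \delta - 2^{-p}$. There are two cases.

\begin{itemize}
\item If $i < L$ and $\sigma(f|_{\rho_{i+1}}) \ge 2^{-p-1}$, then by \cref{lm:hitting} a $k$-CNF for $f|_{\rho_{i+1}}$ has a hitting set of size at most $2^k(p+1)$. We add this set to the backdoor. By \cref{clm:step}, $f_{i+1}$ is a $(k-1, h_{i+1})$-function, and we continue with $i+1$.

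\item Otherwise $\sigma(f) - \sigma(f_i) \le 2^{-p-1}$ by the ordering of the assignments. Thus $\sigma(f) \le \delta - 2^{-p-1}$, and we stop.
\end{itemize}

We stop at some $i \le L$. By \cref{clm:step} and Fact~\ref{fact:ackermann}, at that point
\[
  p + 1 \le h_{i+1} \le A^{(4 \cdot 2^h + 4)}(h) \le A_{k+1}(h + 4 \cdot 2^h + 4) \le A_{k+1}(4^h). \qedhere
\]
\end{proof}

For $3$-CNFs, \cref{lm:hitting,lm:backdoor} alone bound $G_3(b)$ by a tower of height $2^{O(b)}$. The dichotomy is what brings the height down to $b + O(1)$.

\begin{proof}[Proof of \cref{thm:upper}]
Fix $k$ and $q$, and define
\[
  x_0 = 4^{k+2} q, \qquad x_b = p_{k-2}(x_{b-1}^3).
\]
Clearly $x_b \ge x_{b-1} + 2$. We first prove, by induction on $b$ and for all admissible $\delta$ (including $\delta > 1$), that $\sigma(\phi) < \delta$ implies $\sigma(\phi) \le \delta - 2^{-x_b}$.

Let $b = 0$, so that $\delta \ge 1$. If $\delta > 1$, then $\delta - \sigma(\phi) \ge 1/q$. If $\delta = 1$, then $\phi$ has a clause and $\delta - \sigma(\phi) \ge 2^{-k}$. Both bounds are at least $2^{-x_0}$.

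Let $b \ge 1$ and apply \cref{lm:dichotomy} with $x = x_{b-1}$. Suppose first that $\sigma(\phi|_{\ell=0}) \le 2^{-x-1}$ for some literal $\ell$. We have $\sigma(\phi|_{\ell=1}) \le 2\sigma(\phi) < 2\delta$, and the threshold $2\delta$ is admissible for $b-1$. Therefore $\sigma(\phi|_{\ell=1}) \le 2\delta - 2^{-x}$, and
\[
  \sigma(\phi) \le \tfrac12\left(2\delta - 2^{-x} + 2^{-x-1}\right) = \delta - 2^{-x-2} \le \delta - 2^{-x_b}.
\]
In the other case $\phi$ is a $(k-2, x^3)$-function. Since $x \ge q + b - 1$, the denominator of $\delta$ is at most $q2^b \le 2^{x^3}$. Now \cref{lm:backdoor} gives $\sigma(\phi) \le \delta - 2^{-x_b}$, which completes the induction.

It remains to show that $x_b \le A_k(b+j+6)$. Put $y_b = x_b^4$ if $k = 3$, and $y_b = 2^{x_b^4}$ if $k \ge 4$. We check that $y_{b+1} \le A_{k-1}(y_b)$. For $k = 3$ this reads $2^{8x_b^3} \le 2^{x_b^4}$, which holds as $x_b \ge 8$. For $k \ge 4$ write $A = A_{k-1}$ and $u = 4^{x_b^3}$, so that $x_{b+1} = A(u)$. By Fact~\ref{fact:ackermann}, $A(u)^4 \le 2^{A(u)} \le A(u+1)$, and hence
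\[
  y_{b+1} \le 2^{A(u+1)} \le A(u+2) \le A(y_b).
\]

Next we bound $y_0$. We have
\[
  4\log x_0 = 8k + 16 + 4\log q \le A_k(j+4).
\]
For $j = 0$ the inequality is in Fact~\ref{fact:ackermann}, since then $q = 1$. For $j \ge 1$ the number $z = A_k(j+3)$ is at least $8k+16$ and at least $q$, so the middle expression is at most $5z \le 2^z \le A_k(j+4)$. Exponentiating twice gives $y_0 \le 2^{x_0^4} \le A_k(j+6)$. Altogether
\[
  x_b \le y_b \le A_{k-1}^{(b)}(A_k(j+6)) = A_k(b+j+6). \qedhere
\]
\end{proof}

\section{Formulas just below the threshold}

In this section we construct formulas that are one satisfying assignment short of a power of two. A \emph{term} is a conjunction of literals on distinct variables.

\begin{definition}
Let $c \ge 0$ and $t \ge 1$. A CNF $\phi$ is a \emph{$(c,t)$-formula} if it is defined on $c + t - 1$ variables, has exactly $2^t - 1$ satisfying assignments, and is implied by some term with $c$ literals. In particular,
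\[
  \sigma(\phi) = 2^{1-c}\left(1 - 2^{-t}\right).
\]
\end{definition}

The empty formula on no variables is a $(0,1)$-formula, and a single clause with $k$ literals is a $(1,k)$-formula. Our aim is to make $t$ huge while $c$ stays small.

The main operation is the following. Let $T$ be a term with $c$ literals that implies $\phi$. Let $\psi$ be a CNF that contains no variable of $T$, and let $y$ be a new variable. Define
\[
  \phi \oplus_T \psi = \phi \wedge \bigwedge_{\ell \in T} (\neg y \vee \ell) \wedge \bigwedge_{C \in \psi} (\neg y \vee C).
\]
For $y = 0$ this is $\phi$. For $y = 1$ it is equivalent to $T \wedge \psi$, because $T$ implies $\phi$. Hence
\begin{equation}\label{eq:glue}
  \sigma(\phi \oplus_T \psi) = \tfrac12 \sigma(\phi) + 2^{-c-1}\sigma(\psi).
\end{equation}
The term $T \wedge \neg y$ implies $\phi \oplus_T \psi$. The clauses of $\phi$ do not get longer, so for $k \ge 2$ the result is a $k$-CNF whenever $\phi$ is a $k$-CNF and $\psi$ is a $(k-1)$-CNF.

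\begin{lemma}\label{lm:operations}
Let $k \ge 2$ and let $\phi$ be a $k$-CNF that is a $(c,t)$-formula. Each of the following operations produces a $k$-CNF.
\begin{enumerate}
\item \emph{Padding} gives a $(c+1, t)$-formula and adds one clause.
\item \emph{Doubling} gives a $(c+1, 2t)$-formula and adds $t$ clauses.
\item \emph{Gluing} a $(k-1)$-CNF that is a $(t,t')$-formula with $m$ clauses gives a $(c+1, t+t')$-formula and adds $c + m$ clauses.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be a term with $c$ literals that implies $\phi$. In each case we use a new variable $y$, and $T \wedge \neg y$ implies the new formula.

To pad, add the unit clause $\neg y$. To double, take $t$ further variables $z_1, \ldots, z_t$ and add the clauses $\neg y \vee z_i$. The number of satisfying assignments becomes $(2^t - 1)(2^t + 1) = 2^{2t} - 1$, and there are $c + 2t$ variables.

To glue a $(t,t')$-formula $\psi$, rename its $t + t' - 1$ variables so that they are the $t - 1$ variables of $\phi$ outside $T$ together with $t'$ new ones. Then $\phi \oplus_T \psi$ has $c + t + t'$ variables. It has $(2^t - 1)2^{t'}$ satisfying assignments with $y = 0$ and $2^{t'} - 1$ with $y = 1$, which makes $2^{t+t'} - 1$ in total.
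\end{proof}

\begin{example}
Doubling the empty formula $c$ times gives a $2$-CNF with parameters $(c, 2^c)$. The first satisfaction probabilities are $3/4$, $15/32$ and $255/1024$; the value $15/32$ already appears in~\cite{Tan22}. Repeatedly gluing these $2$-CNFs, starting from the empty formula, gives $3$-CNFs with parameters
\[
  (1,3), \quad (2,11), \quad (3, 2059), \quad (4, 2059 + 2^{2059}).
\]
The third has satisfaction probability $\frac14 - 2^{-2061}$. Gluing the fourth to a single clause with four literals gives a $4$-CNF that is a $(2,t)$-formula with $t > 2^{2059}$.
\end{example}

For the hardness results we must also be able to stop at a prescribed precision.

\begin{theorem}\label{thm:construction}
Let $k \ge 2$, $c \ge 0$ and $s \ge 1$. There is a $k$-CNF with at most $c + t^2$ clauses that is a $(c,t)$-formula for some $t$ with
\[
  \min\{s, A_k(c)\} \le t < 2s.
\]
The formula and its term can be constructed in time polynomial in $k + c + s$.
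\end{theorem}

\begin{proof}
We use induction on $k$, and for fixed $k$ induction on $c$. For $c = 0$ take the empty formula. Suppose that $\phi$ is a $(c,t)$-formula as in the statement. We construct one for $c + 1$ and the same $s$.

If $t \ge s$, we pad. Assume that $t < s$, and hence $t \ge A_k(c) \ge c$. If $k = 2$, we double. Then $2^{c+1} \le 2t < 2s$, and there are at most $c + t^2 + t \le (c+1) + (2t)^2$ clauses.

If $k \ge 3$, we apply the theorem with parameters $k-1$, $t$ and $s - t$. This gives a $(k-1)$-CNF with at most $t + t'^2$ clauses that is a $(t,t')$-formula, where
\[
  \min\{s - t, A_{k-1}(t)\} \le t' < 2(s-t).
\]
We glue it to $\phi$. Since $A_{k-1}(t) \ge A_{k-1}(A_k(c)) = A_k(c+1)$, we get $\min\{s, A_k(c+1)\} \le t + t' < 2s$. As $c + t \le 2tt'$, the number of clauses is at most
\[
  (c + t^2) + c + (t + t'^2) \le (c+1) + (t+t')^2.
\]

Every operation performed in the recursion accounts for at least one clause of the output, and each clause is accounted for by at most $k$ operations. So the construction takes polynomial time.
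\end{proof}

\begin{theorem}\label{thm:gap}
For all $k \ge 3$ and $b \ge 0$,
\[
  A_k(b+1) \le G_k(b) \le A_k(b+6).
\]
\end{theorem}

\begin{proof}
The upper bound is \cref{thm:upper} with $q = 1$ and $j = 0$. For the lower bound apply \cref{thm:construction} with $c = b+1$ and $s = A_k(b+1)$. The resulting $k$-CNF has satisfaction probability $2^{-b} - 2^{-b-t}$ with $t \ge A_k(b+1)$.
\end{proof}

The same lemmas show that $2^{b+1} \le G_2(b) \le 4^{4b+4}$. The lower bound is \cref{thm:construction}. For the upper bound we may assume that $\sigma(\phi) \ge 2^{-b-1}$. Then $\phi$ is a $(1, 4b+4)$-function by \cref{lm:hitting}, and \cref{lm:backdoor} applies.

Tantau~\cite{Tan22} showed that the inequality $\sigma(\phi) < \delta$ is always witnessed by a set of clauses whose size depends only on $k$ and $\delta$. We can now say how large this set has to be.

\begin{corollary}
Let $k \ge 3$ and let $\delta \in (0,1]$ be a multiple of $2^{-b}$. Every $k$-CNF $\phi$ with $\sigma(\phi) < \delta$ has a subformula $\psi$ with $\sigma(\psi) < \delta$ and at most $A_k(b+7)$ clauses. For $\delta = 2^{-b}$ there is such a $\phi$ for which every subformula $\psi$ with $\sigma(\psi) < \delta$ contains at least $A_k(b+1)$ variables.
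\end{corollary}

\begin{proof}
Let $\psi$ be a minimal subformula with $\sigma(\psi) < \delta$, and put $G = A_k(b+6)$. By \cref{thm:gap}, deleting any clause raises $\sigma(\psi)$ by at least $2^{-G}$. So for each clause, the assignments that falsify this clause and no other clause of $\psi$ have measure at least $2^{-G}$. These sets are disjoint, and thus $\psi$ has at most $2^G \le A_k(b+7)$ clauses.

For the second part let $\phi$ be a $(b+1, t)$-formula with $t \ge A_k(b+1)$. A subformula with satisfaction probability below $2^{-b}$ has exactly $2^t - 1$ satisfying assignments on the $b + t$ variables of $\phi$. This number is odd, so every variable occurs in the subformula.
\end{proof}

\section{Threshold \texorpdfstring{$k$}{k}-SAT}

We now turn the two bounds on the gap into an algorithm and a matching hardness result. Running times refer to a random access machine, $\card{\phi}$ is the length of $\phi$, and $n$ is its number of variables.

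\subsection{The algorithm}

As in~\cite{Tan22}, we combine the gap with Trevisan's approximation algorithm~\cite{Tre04}. We include the argument because we need the dependence on $k$.

\begin{theorem}\label{thm:algorithm}
Let $k$, $b$, $j$, $q$ and $\delta \le 1$ be as in \cref{thm:upper}. Given a $k$-CNF $\phi$, one can decide deterministically whether $\sigma(\phi) \ge \delta$ in time $O(A_k(b+j+8)\card{\phi})$. The implied constant is absolute.
\end{theorem}

\begin{proof}
Put $G = A_k(b+j+6)$. We compute an estimate of $\sigma(\phi)$ recursively. If $\phi$ has no clause, return $1$, and if it has an empty clause, return $0$. Otherwise find greedily a maximal family of clauses with pairwise disjoint sets of variables. If this family has more than $2^k(G+1)$ members, return $0$; in this case
\[
  \sigma(\phi) \le (1 - 2^{-k})^{2^k(G+1)} < 2^{-G-1}.
\]
If not, its at most $k2^k(G+1)$ variables form a hitting set. Return the average of the estimates for all restrictions of $\phi$ by assignments to these variables.

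Averaging preserves an additive error bound, so the final estimate $\tilde\sigma$ satisfies $\sigma(\phi) - 2^{-G-1} \le \tilde\sigma \le \sigma(\phi)$. By \cref{thm:upper}, $\sigma(\phi) \ge \delta$ if and only if $\tilde\sigma > \delta - 2^{-G}$.

The width drops with every level of the recursion, so the depth is at most $k$. Since $G \ge 2^{8k+16}$, the recursion tree has at most $2^{k^2 2^k (G+1)} \le 2^{G^2}$ leaves. Each node takes time $O(\card{\phi})$, apart from arithmetic on numbers with $O(G^2)$ digits. The total time is $2^{O(G^2)}\card{\phi} = O(2^{2^G}\card{\phi})$, and $2^{2^G} \le A_k(b+j+8)$ by Fact~\ref{fact:ackermann}.
\end{proof}

\subsection{Hardness}

We start from $2$-CNFs with a tiny threshold. The next lemma is standard. Its proof combines the consistency graph of~\cite{FGLSS96} with a familiar weighting of independent sets (see, e.g.,~\cite{DGGJ04}).

\begin{lemma}\label{lm:twocnf}
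Given a $2$-CNF $\psi$ and an integer $s \ge 4$ in unary, it is $\PP$-hard under polynomial-time many-one reductions to decide whether $\sigma(\psi) \ge 2^{-s}$.
\end{lemma}

\begin{proof}
Let $F$ be a circuit of fan-in at most two with $\nu \ge 1$ inputs and $m$ gates, where the inputs are counted as gates. Let $\#F$ be its number of satisfying assignments. Deciding whether $\#F \ge 2^{\nu-1}$ is $\PP$-complete~\cite{Sim75,Gil77}.

For every gate $g$, consider the assignments $a$ to $g$ and its predecessors that respect the operation of $g$. If $g$ is the output, require also that $a$ gives it the value $1$. Introduce a variable $u_{g,a}$ for each such pair, and let $p \le 4m$ be the number of these variables. Add the clause $\neg u_{g,a} \vee \neg u_{g',a'}$ whenever $a$ and $a'$ disagree on some gate. A solution of these clauses has at most $m$ true variables, and exactly $\#F$ solutions have $m$ true variables.

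Put $w = p+1$. For each variable $u$ take $w$ new variables $z$ and add the clauses $u \vee \neg z$. A solution with $i$ true variables $u$ now extends in $2^{wi}$ ways. So the resulting $2$-CNF $\psi$ has $\#F \cdot 2^{wm} + Z$ satisfying assignments, where
\[
  0 \le Z \le 2^p \cdot 2^{w(m-1)} < 2^{wm}.
\]
Thus $\#F \ge 2^{\nu-1}$ if and only if $\sigma(\psi) \ge 2^{-s}$, where $s = p(w+1) - wm - \nu + 1$. A unit clause on a new variable increases $s$ by one, so we can ensure that $s \ge 4$.
\end{proof}

The formulas of the previous section let us exchange a tiny threshold for a much larger one, at the price of one unit of width.

\begin{lemma}\label{lm:reduction}
Let $k \ge 3$, $b \ge 0$ and $0 \le s < A_k(b)$. Given a $(k-1)$-CNF $\psi$, one can construct in time polynomial in $k + b + s + \card{\psi}$ a $k$-CNF $\phi$ with more than $s$ variables such that
\[
  \sigma(\phi) \ge 2^{-b} \quad \text{if and only if} \quad \sigma(\psi) \ge 2^{-s}.
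\]
\end{lemma}

\begin{proof}
By \cref{thm:construction} we can build a $k$-CNF $\chi$ that is a $(b,t)$-formula with $s + 1 \le t < 2(s+1)$, on variables disjoint from those of $\psi$. Let $T$ be its term. Let $\psi'$ be $\psi$ together with $t - 1 - s$ unit clauses on new variables, and put $\phi = \chi \oplus_T \psi'$. This $k$-CNF has at least $b + t > s$ variables. By~\eqref{eq:glue},
\[
  \sigma(\phi) = 2^{-b}\left(1 - 2^{-t}\right) + 2^{-b-1} \cdot 2^{-(t-1-s)}\sigma(\psi) = 2^{-b} + 2^{-b-t}\left(2^s\sigma(\psi) - 1\right). \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:hardness}
Fix $k \ge 3$. Threshold $k$-SAT is $\PP$-complete even when restricted to thresholds $2^{-b}$ with $1 \le b \le \alpha_k(n)$. Moreover, unless $\Ptime = \PP$, no algorithm decides $\sigma(\phi) \ge 2^{-b}$ for all $k$-CNFs $\phi$ and all $b \ge 1$ in time $A_k(b-1)\card{\phi}^{O(1)}$.
\end{theorem}

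\begin{proof}
The problem compares a $\#\Ptime$ function with a given number, so it is in $\PP$. Let $(\psi, s)$ be an instance from \cref{lm:twocnf}, and apply \cref{lm:reduction} with $b = \alpha_k(s+1) \ge 1$. The resulting formula has $n \ge s+1$ variables, so $b \le \alpha_k(n)$. This proves completeness. By the minimality of $b$ we have $A_k(b-1) \le s$. Hence an algorithm as in the statement would solve these instances in polynomial time.
\end{proof}

In particular, unless $\Ptime = \PP$, no elementary function of $1/\delta$ can serve as the factor in the running time for $3$-CNFs. The range of $b$ in \cref{thm:hardness} is also tight up to an additive constant. If $b \le \alpha_k(n) - 10$, then $A_k(b+9) < n$ and so $A_k(b+8) < \log n$. In this range \cref{thm:algorithm} runs in time $O(\card{\phi}\log n)$.

\subsection{Majority-SAT}

Finally, we fix the threshold $1/2$ and let the width grow with the number of variables.

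\begin{theorem}\label{thm:majority}
Consider the problem of deciding whether a CNF $\phi$ with $n$ variables has $\sigma(\phi) \ge 1/2$.
\begin{enumerate}
\item For formulas of width at most $\alpha(n) - 1$ it can be solved in time $O(\card{\phi}\log n)$.
\item For formulas of width at most $\alpha(n) + 1$ it is $\PP$-complete.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part let $k < \alpha(n)$ be the width of $\phi$. If $k \le 10$, then \cref{thm:algorithm} gives linear time. If $k > 10$, then $2^{A_k(9)} \le A_k(10) \le A_k(k) < n$. So \cref{thm:algorithm} with $b = q = 1$ and $j = 0$ gives time $O(A_k(9)\card{\phi}) = O(\card{\phi}\log n)$.

For the second part, membership in $\PP$ is clear. Let $(\psi, s)$ be an instance from \cref{lm:twocnf} and put $k = \alpha(s+1)$. Since $s + 1 > A_2(2)$, we have $k \ge 3$. Also $k \le s+1$ and $s < A_k(k)$. By \cref{lm:reduction} with $b = k$, we obtain in polynomial time a $k$-CNF $\chi$ with more than $s$ variables such that $\sigma(\chi) \ge 2^{-k}$ if and only if $\sigma(\psi) \ge 2^{-s}$.

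Let $C = z_1 \vee \cdots \vee z_{k+1}$ be a clause on new variables, let $T = z_1$, and put $\phi = C \oplus_T \chi$. By~\eqref{eq:glue},
\[
  \sigma(\phi) = \tfrac12\left(1 - 2^{-k-1}\right) + \tfrac14\sigma(\chi) = \tfrac12 + \tfrac14\left(\sigma(\chi) - 2^{-k}\right).
\]
Thus $\sigma(\phi) \ge 1/2$ if and only if $\sigma(\psi) \ge 2^{-s}$. The formula $\phi$ has $n \ge s+1$ variables, so its width is $k + 1 \le \alpha(n) + 1$.
\end{proof}

\section{Conclusion}

We have determined the spectral gaps of $k$-CNFs, and the cost of deciding a threshold, up to an additive constant in the argument of $A_k$. The exact gaps remain open. Are the formulas obtained by doubling and gluing the closest ones to the thresholds $2^{-b}$? For instance, is $\gap_3(1/2) = 2^{-12}$?

Our hard instances rely on exact cancellation between probabilities that are powers of two. It would be interesting to know what happens when each variable is true with some other fixed probability, or when the variables range over a larger domain. Does the width still determine the level of the Ackermann hierarchy?

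\end{document}
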